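\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rb}{\bar\rho}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\geom}{\mathrm{geom}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
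\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Chevalley Groups as Galois Groups over $\F_p(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected Chevalley group and $p$ a prime. We prove that
$G(\F_{\ell^k})$ is the Galois group of a regular extension of $\F_p(t)$ for
infinitely many $k$ when the prime $\ell\ne p$ is given, and for a positive
proportion of the primes $\ell$ when $k$ is given.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and $K=\F_p(t)$. Let $G$ be a split, simply connected,
almost simple group scheme over $\Z$, such as $\SL_n$, $\mathrm{Spin}_n$, or
$E_8$. This paper concerns the inverse Galois problem over $K$ for the groups
$G(\F_{\ell^k})$, where $\ell$ is a prime different from $p$.

\begin{defn}
A finite group is \emph{regular over $\F_p$} if it is isomorphic to
$\Gal(L/K)$ for a Galois extension $L/K$ whose field of constants is $\F_p$.
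\end{defn}

The regular inverse Galois problem in characteristic $p$ asks whether every
finite group has this property. For the two-parameter family
$G(\F_{\ell^k})$, the first questions are what Dieulefait and Wiese \cite{DW}
call the vertical and horizontal problems: to realize infinitely many members
with $\ell$ given, and infinitely many with $k$ given. We solve both, for every
$G$ and every $p$.

\begin{thm}\label{vertical}
For every prime $\ell\ne p$ and every positive integer $m$, there is a positive
multiple $k$ of $m$ such that $G(\F_{\ell^k})$ is regular over $\F_p$.
\end{thm}

\begin{thm}\label{horizontal}
For every positive integer $k$, there is a set of primes $\ell$ of positive
density for which $G(\F_{\ell^k})$ is regular over $\F_p$.
\end{thm}

There are no exceptions for small $p$ or $\ell$, and the extensions we
construct ramify at no more than seven places of $K$. Regularity passes to
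quotient groups and survives extension of constants, so we obtain the following.

\begin{cor}
For the pairs $(\ell,k)$ in Theorems \ref{vertical} and \ref{horizontal}, the
group $G(\F_{\ell^k})$ and its quotient by its center are Galois groups over
every Hilbertian field of characteristic $p$, and in particular over every
global field of characteristic $p$.
\end{cor}

For example, infinitely many of the simple groups $E_8(2^k)$ are Galois groups
over $\F_3(t)$. We do not obtain every pair $(\ell,k)$, and we do not treat the
twisted groups of Lie type.

Let us set these theorems beside earlier work. Any given finite group has a
regular realization over $\F_q(t)$ once $q$ is large enough in terms of the
group \cite{FV,Pop}; our difficulty is that the base field stays fixed while
the group grows. Groups of Lie type in the characteristic of the base field are
accessible through the Lang isogeny \cite{Nori,AM}, which is of no use when
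$\ell\ne p$. Rigidity methods \cite{MM} give regular realizations over $\Q$,
which can be reduced modulo suitable primes. Their successes concern small $k$,
as for $E_8(\F_\ell)$ in \cite{Yun,GM}, or groups whose rank grows with $k$.

The closest results are those obtained over $\Q$ from automorphic forms. Wiese
\cite{Wiese} treated the vertical problem in type $A_1$, and Khare, Larsen, and
Savin \cite{KLS1,KLS2} treated it in types $B_n$, $C_n$, and $G_2$. The
horizontal problem is treated in types $A_1$ and $C_n$ in \cite{DW,ADSW}. In
several of these results the group realized is either the simple group or an
extension of it of degree two, and one does not know which. None of them is a
regular realization, so they give nothing in characteristic $p$. For $F_4$ and
$E_8$, we know of no earlier realization with $k$ unbounded over any fixed
global field of characteristic different from $\ell$.

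Our method is to deform a Galois representation with finite image to one with
Zariski-dense image, to place the latter in a compatible system, and to reduce
modulo $\ell$. Deformation from a finite subgroup without invariants in the Lie
algebra is used for Fuchsian groups by Larsen and Lubotzky \cite{LL}. Lifting by
a dimension count, and passing from one prime to another, are methods of Khare
and Wintenberger \cite{KW}. Over function fields they rest on de Jong's
conjecture \cite{dJ,Ga} and on L.~Lafforgue's theorem \cite{Laf}, and were
developed for general $G$ by B\"ockle, Harris, Khare, and Thorne \cite{BHKT}.
The idea of forcing a large residual image by an auxiliary place chosen with
respect to all extensions of small degree, and then applying the theorem of
Larsen and Pink \cite{LP}, comes from \cite{KW,KLS1}. The last step in the proof
of Theorem~\ref{horizontal} follows \cite{DW}. What we add is a set of local
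conditions which works in all types at once and determines the residual image
exactly.

In \S\ref{s:wild} we construct the initial representation, which is wildly
ramified at $\infty$. In \S\ref{s:lift} we show how to impose tame conditions at
other places. In \S\ref{s:large} we choose these conditions so that the residual
images are large. In \S\ref{s:exact} we rule out twisted groups, diagonal
automorphisms, and extensions of the constant field, and so prove
Theorems~\ref{vertical} and~\ref{horizontal}.

Throughout, $T$ is a split maximal torus of $G$, with cocharacter lattice $Y$
and Weyl group $W$. We write $\g$ for the Lie algebra, $Z$ for the center, $h$
for the Coxeter number, and $\delta\in Y$ for the sum of the positive coroots.
The order of the group scheme $Z$ is denoted $f$; it divides $|W|$. The
conjugacy class of the semisimple part of $x$ is denoted $[x]$. As $G$ is simply
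connected, the centralizer of a regular semisimple element is a maximal torus
\cite{St2}. We write $\Gamma_K$ for the absolute Galois group of $K$, and $D_v$,
$I_v$, $q_v$ for the decomposition group, inertia group, and size of the residue
field at a place $v$. The letter $\lambda$ denotes a finite place of $\Qb$ not
dividing $p$, and $\Qb_\lambda$, $\Zb_\lambda$, $\Fb_\lambda$ have their usual
meanings. A \emph{representation} is a continuous homomorphism from $\Gamma_K$
to a group of points of $G$, unramified almost everywhere. A bar denotes
reduction modulo $\lambda$.

\section{A Wild Local Condition}\label{s:wild}

We begin by recalling two theorems on finite subgroups of algebraic groups. A
\emph{Steinberg endomorphism} is an endomorphism some power of which is a
standard Frobenius map.

\begin{thm}[{Larsen and Pink \cite[Theorems 0.5 and 0.6]{LP}}]\label{LP}
There is a representation $V$ of $G^{\ad}$ over $\Z$ with the following
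property. Let $\ell$ be a prime and $\Gamma\subset G^{\ad}(\Fb_\ell)$ a finite
subgroup. If every $\Gamma$-stable subspace of $V\otimes\Fb_\ell$ is
$G^{\ad}$-stable, then for some Steinberg endomorphism $F$, the group $\Gamma$
lies between $(G^{\ad})^F$ and its commutator subgroup.
\end{thm}

\begin{thm}[{Martin \cite[Theorem 1.2]{Martin}}]\label{Martin}
Over an algebraically closed field, the homomorphisms from a given finite group
to $G$ have only finitely many closed orbits under conjugation.
\end{thm}

A homomorphism whose image lies in no proper parabolic subgroup has a closed
orbit (see \cite[\S3.1]{BHKT}). Such homomorphisms therefore fall into finitely
many conjugacy classes, each of which has a member defined over the algebraic
closure of the prime field.

Fix an integer $a$ so large that the group $P=T[p^a]$ satisfies the following
conditions.
\begin{enumerate}
\item[(A1)] $p^a>2^{\rank G}$.
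\item[(A2)] Distinct weights of $V\oplus\g$ have distinct restrictions to $P$.
\item[(A3)] $P$ contains an element whose $f$th power is regular.
\end{enumerate}
These are conditions on $Y/p^aY$, so they hold over every algebraically closed
field of characteristic different from $p$.

Let $c\in W$ be a Coxeter element and $n\in N_G(T)(\Qb)$ a representative of it.
The determinant of $1-c$ on $Y$ is $f$. It follows that all elements of $nT$ are
conjugate under $T$, and that $n$ has finite centralizer in $N_G(T)$. In
particular, $n$ has finite order. Put $J=P\langle n\rangle$.

\begin{prop}\label{seed}
There is a representation $\rho_0\colon\Gamma_K\to N_G(T)(\Qb)$ with finite
image, unramified outside $\{0,\infty\}$ and tame at $0$, such that
$\rho_0(I_\infty)=J$.
\end{prop}

\begin{proof}
Write the order of $n$ as $o=p^bo'$, with $p\nmid o'$, and choose $j$ congruent
to $p$ modulo $o'$ and to $1$ modulo $p^b$. Then $j$ is prime to $h$. Since the
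characters of $W$ are rational, $c^j$ is conjugate to $c$, so there exists
$n'\in N_G(T)(\Qb)$ with $n'nn'^{-1}=n^j$. A power of $n'$ centralizes $n$, so
$n'$ has finite order. Choose $e$ with $n'^e=1$ and $p^e\equiv1\pmod{o'}$.

Let $L$ be the compositum of $\F_{p^e}(t^{1/o'})$ with the Artin--Schreier--Witt
extension of $K$ defined by the Witt vector $(t,0,\ldots,0)$ of length $b$. Then
$$\Delta:=\Gal(L/K)=\Z/o\rtimes\Z/e,$$
where the generator of $\Z/e$ acts by $j$. The extension is unramified outside
$\{0,\infty\}$ and tame at $0$. There is one place above $\infty$, and its
inertia group is $\Z/o$. Map $\Delta$ to $N_G(T)(\Qb)$ by sending the two
generators to $n$ and $n'$. It remains to enlarge the inertia group by $P$.

Let $x$ generate a normal basis of $L/K$ and be integral over $\F_p[t]$. Let $B$
be the finite set of non-zero $\F_p$-linear combinations of its conjugates. For
$y\in B$, the $g\in K^\times$ with $gy\in L^p$ form at most one coset of
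$K^{\times p}$. After multiplying $x$ by a suitable polynomial, we may therefore
assume that $dy\ne0$ for all $y\in B$. Put $x_i=t^{pN_i}x$ for
$1\le i\le\rank G$, where $N_1$ and the differences $N_{i+1}-N_i$ are large.

Complete $L$ above $\infty$ and extend constants, obtaining a field
$\Fb_p((\theta))$ with normalized valuation $\nu$. We claim that no non-trivial
$\F_p$-linear combination $\xi$ of the elements $\sigma x_i$, $\sigma\in\Delta$,
is of the form $g^p-g$ in this field. If $i$ is the largest index occurring in
$\xi$, then $\nu(\xi)$ and $\nu(d\xi)$ both equal $-poN_i+O(1)$, where the
implied constant depends only on $x$. But $\xi=g^p-g$ would give
$$\nu(d\xi)=\nu(dg)\ge\nu(g)-1=-oN_i+O(1),$$
which is impossible. This proves the claim.

Let $L'/L$ be the compositum of the extensions defined by the Witt vectors
$(\sigma x_i,0,\ldots,0)$ of length $a$. It is Galois over $K$, and is unramified
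over $L$ away from $\infty$. Its Galois group over $L$ embeds in $P^\Delta$, the
product of copies of $P$ indexed by $\Delta$. By the claim, the inertia group
above $\infty$ maps onto the Frattini quotient of $P^\Delta$, so it is all of
$P^\Delta$. The natural embedding of $\Gal(L'/K)$ in the wreath product
$P\wr\Delta$ is thus an isomorphism. We define $\rho_0$ by composing the natural
surjection $P\wr\Delta\to P\rtimes\Delta$ with the map to $N_G(T)(\Qb)$.
\end{proof}

We fix $\rho_0$ from now on. Let $I^0=I_\infty\cap\ker\rho_0$, and identify
$I_\infty/I^0$ with $J$.

\begin{defn}
Let $\Omega$ be an algebraically closed field of characteristic different from
$p$. A homomorphism $\phi\colon D_\infty\to G(\Omega)$ is \emph{anchored} if it
is trivial on $I^0$, it is injective on $P$, and $\phi(P)$ contains a regular
semisimple element. A representation of $\Gamma_K$ is \emph{anchored} if its
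restriction to $D_\infty$ is anchored and it is tame at all other places.
\end{defn}

\begin{lem}\label{anchor}
Let $\phi\colon D_\infty\to G(\Omega)$ be anchored.
\begin{enumerate}
\item $\phi(P)=T'[p^a]$ for a maximal torus $T'$.
\item $\phi(J)$ has centralizer $Z(\Omega)$ and lies in no proper parabolic
subgroup. If $f\ne0$ in $\Omega$, it has no non-zero invariants in $\g$.
\item $\phi$ factors through a finite quotient $D$ of $D_\infty$ which does not
depend on $\phi$ or $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
The abelian group $\phi(P)$ lies in the centralizer $T'$ of any of its regular
elements, and (1) follows by comparing orders. Hence $\phi(n)$ normalizes $T'$.
Let $w$ be its image in the Weyl group. As $\phi$ intertwines $c$ on $T[p^a]$
with $w$ on $T'[p^a]$, we have $\det(1-w)\equiv f\pmod{p^a}$. Both sides lie
between $0$ and $2^{\rank G}$, so they are equal by (A1).

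The kernel of $1-w$ on $T'$ is therefore a group scheme of order $f$. It contains
$Z$, so it equals $Z$, and this determines the centralizer. A parabolic subgroup
containing $\phi(J)$ contains $T'$, and its Weyl group contains $w$. Since $w$
fixes no non-zero vector, the subgroup is $G$. By (A2), the invariants of
$\phi(P)$ in $\g$ form the Lie algebra of $T'$, on which $1-w$ has determinant
$f$. This proves (2).

Let $D^0=D_\infty\cap\ker\rho_0$. Since $[D^0,I_\infty]\subset I^0$, part (2)
gives $\phi(D^0)\subset Z(\Omega)$. Now $D^0/I^0\cong\widehat\Z$, and $\phi$ is
trivial on the inverse image of $f\widehat\Z$. This proves (3).
\end{proof}

The next lemma says that the condition is preserved by each of the operations we
shall use.

\begin{lem}\label{permanence}
\leavevmode
\begin{enumerate}
\item The reduction of an anchored homomorphism $D_\infty\to G(\Zb_\lambda)$ is
anchored.
\item Let $A$ be a complete Noetherian local ring whose residue field is finite,
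of characteristic $r\nmid pf$. A continuous homomorphism
$\phi\colon D_\infty\to G(A)$ with anchored reduction is trivial on $I^0$. If
$A\subset\Zb_\lambda$, it is anchored.
\item Let $\phi\colon D_\infty\to G(\Qb_\lambda)$ be continuous. If there is an
anchored $\phi'\colon D_\infty\to G(\Qb_{\lambda'})$ with
$[\phi(\gamma)]=[\phi'(\gamma)]$ for all $\gamma\in I_\infty$, then $\phi$ is
anchored.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel of reduction has no $p$-torsion, and an element of $p$-power order is
regular if and only if its reduction is. This gives (1), and reduces (2) to its
first assertion.

In (2) and (3), $\phi(I^0)$ has pro-order prime to $p$: in the first case it lies
in the kernel of reduction, and in the second it consists of unipotent elements.
Since $[I_\infty,I^0]$ is a pro-$p$ subgroup of $I^0$, it follows that $\phi(I^0)$
is central in $\phi(I_\infty)$. In case (2), the vanishing of invariants in
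Lemma~\ref{anchor}(2) shows, by induction on the powers of the maximal ideal,
that $\phi(I_\infty)$ centralizes no non-trivial element of the kernel of
reduction. In case (3), $\phi(I_\infty)$ contains a regular semisimple element,
so it centralizes no non-trivial unipotent element. Thus $\phi(I^0)=1$ in both
cases. The other conditions in (3) can be read off from the classes
$[\phi(\gamma)]$.
\end{proof}

\section{Lifts and Companions}\label{s:lift}

At each place $v\notin\{0,\infty\}$, fix an arithmetic Frobenius element and a
generator of tame inertia. A tame homomorphism from $D_v$ to $G$ is given by
their images $(x,u)$, which satisfy
\begin{equation}\label{tame}
xux^{-1}=u^{q_v}.
\end{equation}
By a \emph{type} at $v$ we mean a closed subvariety $X_v$ of the variety of
solutions of (\ref{tame}) over $\Qb$, of one of the following three kinds.

\begin{enumerate}
\item A \emph{split type} is defined by $[u]=[s_v]$, where $s_v\in T(\Qb)$ is
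regular, of prime order, and satisfies $s_v^{q_v}=s_v$.
\item A \emph{Coxeter type} is defined by $[u]=[s_v]$, where $s_v\in T(\Qb)$ is
regular, of prime order, and satisfies $s_v^{q_v}=c(s_v)$.
\item If $v$ has even degree, the \emph{Steinberg type} is defined by $[u]=[1]$
and $[x]=[\tau_v]$, where $\tau_v=\delta(q_v^{1/2})\in T(\Z[1/p])$.
\end{enumerate}

The three varieties fiber over $G/T$, with fibers $T$, $nT$, and the sum of the
simple root spaces respectively. In every case, therefore, $X_v$ is irreducible
of dimension $\dim G$.

The arithmetic input for lifting is the following statement, conjectured by de
Jong \cite{dJ} and established by Gaitsgory \cite{Ga} using the formalism of
sheaves with coefficients in $\kappa((y))$. It plays the same role in
\cite[\S5]{BHKT}.

\begin{thm}\label{deJong}
Let $U$ be a smooth curve over $\F_p$ and $\kappa$ a finite field of
characteristic different from $2$ and $p$. Every continuous homomorphism
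$\pi_1(U)\to\GL_N(\kappa((y)))$ has finite image on the geometric fundamental
group.
\end{thm}

\begin{prop}\label{lift}
Let $\lambda$ lie over a prime $r\nmid|J|\,|W|$. Let $\Sigma$ be a finite set of
places other than $0$ and $\infty$, with a type $X_v$ at each, and let
$S=\Sigma\cup\{0,\infty\}$. Let $\rb\colon\Gamma_K\to G(\Fb_\lambda)$ be anchored
and unramified outside $S$. Suppose that for each $v\in\Sigma$, the restriction
$\rb|_{D_v}$ is the reduction of a point of $X_v$ with entries in
$G(\Zb_\lambda)$. Then $\rb$ has an anchored lift $\Gamma_K\to G(\Zb_\lambda)$
which is unramified outside $S$ and has type $X_v$ at each $v\in\Sigma$.
\end{prop}

\begin{proof}
Let $\pi$ be the fundamental group of $\mathbb{P}^1_{\F_p}\setminus S$, and let
$\pi^{\geom}$ be its geometric subgroup. Put $d=\dim G$. Choose a finite
extension of $\Q_r$ in $\Qb_\lambda$ over which all the data are defined, with
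ring of integers $\cO$, uniformizer $\varpi$, and residue field $\kappa$. By
Lemma~\ref{anchor}(2), $I_\infty$ has no invariants in $\g=\g_\kappa$. The same
holds for $\g^*$, since $r\nmid|J|$. In particular, $\rb\colon\pi\to G(\kappa)$
has a universal deformation ring $R_0$ over $\cO$.

We first prove that
\begin{equation}\label{finite}
\dim R_0/\varpi=0.
\end{equation}
If not, then after enlarging $\kappa$ there is a non-trivial deformation
$\rho\colon\pi\to G(\kappa[[y]])$. By Lemma~\ref{permanence}(2),
$\rho|_{I_\infty}$ factors through $J$. As $r\nmid|J|$, we may conjugate so that
$\rho|_{I_\infty}=\rb|_{I_\infty}$. Then $\rho$ is anchored over an algebraic
closure $\Omega$ of $\kappa((y))$.

By Theorem~\ref{deJong}, $\rho(\pi^{\geom})$ is finite. Its intersection with the
kernel of reduction is a finite $r$-group normalized by $\rho(J)$. Since
$\rho(J)$ lies in no proper parabolic subgroup, this intersection is trivial by
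the theorem of Borel and Tits \cite{BT}. Hence $\rho(\ker\rb)$ commutes with
$\rho(\pi^{\geom})$, so it is central in $G$, and being congruent to $1$ it is
trivial. Thus $\rho$ has finite image. By Theorem~\ref{Martin},
$\rho=g\rho'g^{-1}$, where $g\in G(\Omega)$ and $\rho'$ is defined over
$\bar\kappa$. The elements conjugating $\rho'|_{I_\infty}$ to $\rb|_{I_\infty}$
form a variety over $\bar\kappa$, which is finite by Lemma~\ref{anchor}(2).
Therefore $g\in G(\bar\kappa)$, and $\rho$ has constant entries. This means that
$\rho=\rb$, a contradiction which proves (\ref{finite}).

Now let $R$ classify tuples $(\rho,(g_v)_{v\in\Sigma})$, where $\rho$ is a lift of
$\rb$ and each $g_v\in G$ reduces to $1$. It is formally smooth over $R_0$ of
relative dimension $(|\Sigma|+1)d$, so
\begin{equation}\label{upper}
\dim R/\varpi=(|\Sigma|+1)d.
\end{equation}
Let $R_v$ classify the lifts of $\rb|_{D_v}$. These are tame, so $R_v$ is a
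completed local ring of the $\cO$-scheme (\ref{tame}). The lifts
$g_v\rho|_{D_v}g_v^{-1}$ make $R$ an algebra over the completed tensor product
$R^{\loc}$ of the $R_v$.

The relative deformation theory is governed by the complex
$$C=\operatorname{Cone}\Bigl(C^\bullet(\pi,\g)\to
\bigoplus_{v\in\Sigma}C^\bullet(D_v,\g)\Bigr)[-1].$$
Namely, the relative tangent space is $Z^1(C)$, and the obstruction to lifting a
tuple through a small extension, with its local restrictions prescribed, lies in
$H^2(C)$; compare \cite[\S2.2]{CHT}. We use the duality and Euler characteristic
theorems of \cite[Chapter I]{Milne}. The local and global Euler characteristics
are zero, so the Euler characteristic of $C$ is zero. We have $H^0(C)=0$. Since
$H^0(\pi,\g^*(1))=0$, the Poitou--Tate sequence shows that $H^2(\pi,\g)$ maps
onto $\bigoplus_{v\in\Sigma}H^2(D_v,\g)$. As $\pi$ and $D_v$ have $r$-cohomological
dimension at most $2$, we get $H^i(C)=0$ for $i\ge3$. Thus $H^1(C)$ and $H^2(C)$
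have the same dimension $b$, and $\dim Z^1(C)=b+d$. It follows that $R$ is the
quotient of a power series ring in $b+d$ variables over $R^{\loc}$ by an ideal
with $b$ generators.

The closure of $X_v$ in $G^2_{\cO}$ is flat over $\cO$, and by hypothesis it
contains $\rb|_{D_v}$. Its completion at this point is a flat quotient of $R_v$
of dimension $1+d$. Let $R^X$ be the quotient of $R$ obtained by imposing all
these conditions. The presentation above gives
$$\dim R^X\ge1+|\Sigma|d+d.$$
By (\ref{upper}), $\varpi$ is not nilpotent in $R^X$. Hence $R^X$ has a point with
values in the integers of a finite extension of $\cO[1/r]$. The corresponding
lift has the required types, and it is anchored by Lemma~\ref{permanence}(2).
\end{proof}

\begin{prop}\label{companions}
Let $\rho\colon\Gamma_K\to G(\Qb_{\lambda_0})$ be anchored, with Zariski-dense
image, unramified outside $S=\Sigma\cup\{0,\infty\}$, and of type $X_v$ at each
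$v\in\Sigma$. Then the classes $[\rho(\Frob_v)]$, $v\notin S$, are all defined
over one number field. For every $\lambda$, there is an anchored representation
$\rho_\lambda\colon\Gamma_K\to G(\Zb_\lambda)$, unramified outside $S$, with the
same Frobenius classes outside $S$ and the same types on $\Sigma$.
\end{prop}

\begin{proof}
The first assertion follows from Lafforgue's theorem \cite{Laf}, applied to the
composition of $\rho$ with each fundamental representation. By
\cite[Theorem 6.5]{BHKT} (see also \cite{Dr}), a Zariski-dense representation in a
semisimple group has a companion $\rho_\lambda$ for every $\lambda$, that is, a
$G(\Qb_\lambda)$-valued representation unramified outside $S$ with the same
Frobenius classes. Its image is compact, so it can be conjugated into
$G(\Zb_\lambda)$.

By a theorem of Deligne \cite[Th\'eor\`eme 9.8]{De}, compatible linear
representations of $\Gamma_K$ have the same traces on the local Weil group at
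every place. Hence $[\rho_\lambda(\gamma)]=[\rho(\gamma)]$ for all $\gamma$ in
these groups. As wild inertia has finite image, $\rho_\lambda$ is tame away from
$\infty$. The types are defined in terms of such classes, so they are preserved,
and Lemma~\ref{permanence}(3) applies at $\infty$.
\end{proof}

We call the family $(\rho_\lambda)$ a \emph{compatible system}.

\section{A Largeness Criterion}\label{s:large}

Let $K_0$ be the fixed field of $\ker\rho_0$. For a finite set $S'$ of places, let
$K(S')$ be the compositum of all tame Galois extensions of $K_0$ of degree at most
$|W|$ which are unramified outside $S'\cup\{0,\infty\}$. The tame fundamental
group of a curve over a finite field is topologically finitely generated, so
$K(S')$ is a finite Galois extension of $K$. The exponent of its Galois group
divides
$$e_0=[K_0:K]\cdot|W|!,$$
and so does the degree of its constant field. Note that $e_0$ does not depend on
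$S'$. The following is immediate from the definition.

\begin{lem}\label{small}
A homomorphism from $\Gamma_K$ to a group of order at most $|W|$ which is trivial
on $I^0$, tame away from $\infty$, and unramified outside $S'\cup\{0,\infty\}$
factors through $\Gal(K(S')/K)$.
\end{lem}

Fix $\iota\in I_\infty$ with $\rho_0(\iota)=n$.

\begin{defn}\label{controlled}
A representation $\rho\colon\Gamma_K\to G(\Zb_\lambda)$ is \emph{controlled} if it
is anchored and is unramified outside $\Sigma\cup\{0,\infty\}$, where the finite
set $\Sigma$ contains places $v_1,v_2,v_3$ with the following properties.
\begin{enumerate}
\item $\rho$ has Steinberg type at $v_1$, Coxeter type at $v_3$, and split type at
$v_2$ and at all other places of $\Sigma$. The order of each $s_v$ exceeds $|W|$.
\item $\Frob_{v_1}$ is conjugate to $\iota$ in $\Gal(K(\emptyset)/K)$.
\item $\Frob_{v_2}$ is conjugate to $\Frob_{v_3}$ in $\Gal(K(\{v_1\})/K)$.
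\end{enumerate}
\end{defn}

Condition (3) makes the image large. Condition (2) will not be needed until
\S\ref{s:exact}.

\begin{prop}\label{large}
Let $\rho$ be controlled. Let $\phi$ be either $\rho$ or its reduction, and in the
second case assume that $\lambda$ does not divide the order of any $s_v$. Then
every subspace of $V$ or of $\g$ which is stable under $\phi(\Gamma_K)$ is stable
under $G$.
\end{prop}

\begin{proof}
Let $H$ be the stabilizer of the subspace, with its reduced structure. By
Lemma~\ref{anchor}(1) and (A2), $H$ contains a maximal torus $T'$ of $G$. Since
$H=H^\circ N_H(T')$, the group $H/H^\circ$ has order at most $|W|$. The
homomorphism $\psi\colon\Gamma_K\to H/H^\circ$ induced by $\phi$ is unramified at
the places of split or Coxeter type, because inertia there acts through a group
of prime order greater than $|W|$. By Lemma~\ref{small}, $\psi$ factors through
$\Gal(K(\{v_1\})/K)$.

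For $i=2,3$, let $(x_i,u_i)$ be the pair describing $\phi$ at $v_i$. The element
$u_i$ is regular semisimple and lies in $H^\circ$, which has the same rank as $G$.
Its centralizer $T_i$ is therefore contained in $H^\circ$. As $x_2$ commutes with
$u_2$, we have $x_2\in T_2\subset H^\circ$. Condition (3) now gives
$x_3\in H^\circ$.

Conjugate so that $T_3=T$ and $u_3$ is $s_{v_3}$ or its reduction. Then
$x_3u_3x_3^{-1}=c(u_3)$, so $x_3$ normalizes $T$ and represents $c$. Thus
$H^\circ$ lies in no proper parabolic subgroup, and it is reductive by \cite{BT}.
Its Weyl group is a reflection subgroup of $W$ containing $c$. By
\cite[Lemma 2]{Carter}, $c$ is a product of $\rank G$ reflections in this subgroup.
Any such reflections generate $W$, because the braid group acts transitively on
these factorizations of $c$ \cite[Proposition 1.6.1]{Bessis}. So every root of $G$
is a root of $H^\circ$, and $H=G$.
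\end{proof}

\begin{cor}\label{dense}
A controlled representation has Zariski-dense image. It belongs to a compatible
system of controlled representations, all with the same $\Sigma$ and the same
types.
\end{cor}

\begin{proof}
By Proposition~\ref{large}, the Lie algebra of the Zariski closure is an ideal of
$\g$. It is non-zero since $\tau_{v_1}$ has infinite order. Now apply
Proposition~\ref{companions}.
\end{proof}

We need one more notion in order to keep track of fields of definition. Let $\cA$
be the finite set of endomorphisms of $Y$ consisting of the automorphisms of the
root system and, in types $B_2$, $F_4$, and $G_2$, their products with the map
induced by the exceptional isogeny. A Steinberg endomorphism in characteristic
$\ell$ which preserves $T$ acts on $Y$ as a power of $\ell$ times an element of
$\cA$ \cite[\S11]{St2}. The scalars in $\cA$ are $\pm1$.

For a prime $r$, we call $s\in T[r]\cong Y/rY$ \emph{generic} if it is regular and
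is not an eigenvector of any element of $\cA\setminus\{\pm1\}$. For large $r$, the
other elements lie in a bounded number of proper subspaces, so generic elements
exist. We say that $r$ is \emph{large} if $r>|J|\,|W|$ and $T[r]$ has a generic
element.

\begin{prop}\label{existence}
Let $M$ be a positive integer and $\cR$ a finite set of large primes. For
infinitely many primes $r_0$, there is a compatible system of controlled
representations such that
\begin{enumerate}
\item the degree of $v_1$ is divisible by $2M$;
\item $s_{v_2}$ and $s_{v_3}$ have order $r_0$;
\item the rest of $\Sigma$ consists of one place $v$ for each $r\in\cR$, and $s_v$
is generic of order $r$.
\end{enumerate}
\end{prop}

\begin{proof}
We use two facts due to Kostant \cite{Kostant}. First, an eigenvector of $c$ on
$Y\otimes\mathbb{C}$ whose eigenvalue is a primitive $h$th root of unity is
regular. Second, if $\xi^2$ is a primitive $h$th root of unity, then $n$ and
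$\delta(\xi)$ are conjugate in $G^{\ad}$. They are then conjugate in $G$, because
$n$ is conjugate to every element of $nZ$.

Suppose first that $\cR$ is empty. Let $N$ be a large multiple of $2Me_0$. By
Zsigmondy's theorem, there is a prime $r_0$ modulo which $p$ has order $hN$. As
$r_0>hN$, we may take $r_0$ as large as we like. Let $\lambda\mid r_0$. We may
assume that $\rho_0$ takes values in $G(\Zb_\lambda)$.

The element $\iota$ acts trivially on constants. By the Chebotarev theorem for
function fields (see \cite[\S2.2]{BHKT}), its class in $\Gal(K(S')/K)$ is the
Frobenius class of a place of any sufficiently large degree divisible by $e_0$.
Apply this first with $S'=\emptyset$ to choose $v_1$, and then with $S'=\{v_1\}$ to
choose $v_2$ and $v_3$, so that
$$\deg v_1\equiv\deg v_3\equiv N,\qquad\deg v_2\equiv0\pmod{hN}.$$
Then $q_{v_1}$ and $q_{v_3}$ have order $h$ modulo $r_0$, while
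$q_{v_2}\equiv1\pmod{r_0}$. At each of the three places, $\rb_0$ is given by a
conjugate of the pair $(\bar n,1)$. We check that this pair lifts to the desired
type.

At $v_1$, the second of Kostant's facts shows that $\bar n$ is conjugate to
$\bar\tau_{v_1}$, so a conjugate of $(\tau_{v_1},1)$ is a lift. At $v_2$, conjugate
$\bar n$ into $T$, lift it to $x\in T(\Zb_\lambda)$, and take $(x,s_{v_2})$ with any
regular $s_{v_2}\in T[r_0]$. Here we use that elements of $T[r_0]$ reduce to $1$.
At $v_3$, take a regular eigenvector of $c$ over $\Z[\zeta_h]$ with eigenvalue
$\zeta_h$, and reduce it modulo the prime $(r_0,\zeta_h-q_{v_3})$. For $r_0$ large,
this gives a regular $s_{v_3}\in T[r_0]$ with $c(s_{v_3})=s_{v_3}^{q_{v_3}}$, and
$(n,s_{v_3})$ is a lift.

Proposition~\ref{lift} now gives a controlled lift of $\rb_0$, and
Corollary~\ref{dense} places it in a compatible system.

We add the primes of $\cR$ one at a time. Given a system $(\rho_\lambda)$ and a new
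prime $r$, choose $\lambda\mid r$. The reduction $\rb_\lambda$ is anchored, and
$\rho_\lambda$ itself supplies local lifts at the places of $\Sigma$. Choose a new
place $v$ which splits completely both in the fixed field of $\ker\rb_\lambda$ and
in $K(\mu_r)$, and a generic $s_v\in T[r]$. The pair $(1,s_v)$ is a lift of split
type at $v$. We apply Proposition~\ref{lift} and Corollary~\ref{dense} again.
\end{proof}

\section{The Exact Image}\label{s:exact}

In this section, $(\rho_\lambda)$ is a system given by Proposition~\ref{existence}
with $\cR=\{r_1,r_2\}$. We write $\tau$ for $\tau_{v_1}$.

\begin{prop}\label{untwisted}
Let $\lambda$ lie over a prime $\ell\notin\{p,r_0,r_1,r_2\}$ which has odd order
modulo $r_1$, and let $\Gamma=\rb_\lambda(\Gamma_K)$. There is a power $q>1$ of
$\ell$, with $q\equiv1\pmod{r_1}$ and $q\equiv\pm1\pmod{r_2}$, such that after
conjugation
$$G(\F_q)\subset\Gamma\subset\{g\in G(\Fb_\ell)\mid g^{-1}F_q(g)\in Z\},$$
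where $F_q$ is the standard $q$-Frobenius map.
\end{prop}

\begin{proof}
By Proposition~\ref{large} and Theorem~\ref{LP}, the image of $\Gamma$ in $G^{\ad}$
lies between $(G^{\ad})^F$ and its commutator subgroup, for some Steinberg
endomorphism $F$. Lift $F$ to $G$. Then $g^{-1}F(g)\in Z$ for all $g\in\Gamma$.

For $i=1,2$, the group $\Gamma$ contains a conjugate $u_i$ of a generic element of
order $r_i$. Since $r_i\nmid f$, we have $F(u_i)=u_i$. So $F$ preserves the torus
centralizing $u_i$. Identifying this torus with $T$, we see that $F$ acts on it as
$q_iA_i$, where $q_i$ is a power of $\ell$ and $A_i\in\cA$. Then $u_i$ is an
eigenvector of $A_i$, so $A_i=\pm1$ and $q_i\equiv A_i\pmod{r_i}$.

No power of $\ell$ is congruent to $-1$ modulo $r_1$, so $A_1=1$. Thus $F$ acts on a
maximal torus as the $q$th power map, where $q=q_1$. By the isogeny theorem and
Lang's theorem, we may conjugate so that $F=F_q$. It follows that $q_2=q$ as well.
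Finally, $G(\F_q)$ is perfect, since $q>r_1$. Hence $\Gamma Z$ contains $G(\F_q)$,
and taking commutator subgroups shows that $\Gamma$ does too.
\end{proof}

At this stage $\Gamma$ might still be larger than $G(\F_q)$, and the extension it
defines might not be regular. We exclude this using the Steinberg place together
with the wild ramification at the rational point $\infty$.

\begin{prop}\label{exact}
In the situation of Proposition~\ref{untwisted}, suppose that
\begin{enumerate}
\item $z\bar\tau$ is not conjugate to $\bar\tau$ for any $z\ne1$ in $Z(\Fb_\ell)$;
\item every anchored homomorphism $D_\infty\to G(\Fb_\ell)$ is conjugate to one with
values in $G(\F_q)$.
\end{enumerate}
Then $\Gamma=G(\F_q)$, and the fixed field of $\ker\rb_\lambda$ has constant field
$\F_p$.
\end{prop}

\begin{proof}
The formula $F_q\circ\rb_\lambda=\chi\cdot\rb_\lambda$ defines a homomorphism
$\chi\colon\Gamma_K\to Z(\Fb_\ell)$, and we must show that it is trivial. The order
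of $Z(\Fb_\ell)$ is prime to $\ell r_0r_1r_2$, so $\chi$ is unramified on $\Sigma$. By
Lemma~\ref{small}, it factors through $\Gal(K(\emptyset)/K)$.

The semisimple part of $\rb_\lambda(\Frob_{v_1})$ is conjugate to $\bar\tau$, which is
fixed by $F_q$. So $\chi(\Frob_{v_1})\bar\tau$ is conjugate to $\bar\tau$. By
hypothesis (1) and Definition~\ref{controlled}(2),
\begin{equation}\label{iota}
\chi(\iota)=\chi(\Frob_{v_1})=1.
\end{equation}

Let $\phi=\rb_\lambda|_{D_\infty}$. By hypothesis (2), $F_q\circ\phi$ is conjugate to
$\phi$. Thus there exists $g\in G(\Fb_\ell)$ with
$$g\phi(\gamma)g^{-1}=\chi(\gamma)\phi(\gamma)\qquad\text{for all }\gamma\in D_\infty.$$
As $\chi^f=1$, the element $g$ commutes with the $f$th power of every element of
$\phi(P)=T'[p^a]$. By (A3), one of these powers is regular, so $g\in T'$. Therefore
$g$ centralizes $\phi(P)$. By (\ref{iota}) it also centralizes $\phi(n)$, so it is
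central by Lemma~\ref{anchor}(2). Hence $\chi$ is trivial on $D_\infty$.

Now $\chi$ is unramified outside $0$ and tame at $0$. The affine line over $\Fb_p$ has
no non-trivial tame covers, so $\chi$ factors through $\Gal(\Fb_p/\F_p)$. As $\infty$
has degree one, $D_\infty$ maps onto this group, and $\chi=1$. The assertion about
constants holds because $G(\F_q)$ has no non-trivial cyclic quotient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vertical}]
By Lemma~\ref{anchor} and Theorem~\ref{Martin}, there are finitely many conjugacy
classes of anchored homomorphisms $D_\infty\to G(\Fb_\ell)$. Choose $k_0$ so that each
has a member with values in $G(\F_{\ell^{k_0}})$. By Zsigmondy's theorem, there are
large primes $r_1$ and $r_2$ such that the order of $\ell$ is odd modulo $r_1$ and
divisible by $2mk_0$ modulo $r_2$. Apply Proposition~\ref{existence} with $M=\ell-1$
and $r_0\ne\ell$, and take $\lambda\mid\ell$.

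Write the number $q$ of Proposition~\ref{untwisted} as $\ell^k$. Since
$\ell^{2k}\equiv1\pmod{r_2}$, the exponent $k$ is divisible by $mk_0$. This gives
hypothesis (2) of Proposition~\ref{exact}. Since $2(\ell-1)$ divides $\deg v_1$, we have
$q_{v_1}^{1/2}\equiv1\pmod\ell$. So $\bar\tau=1$, which gives hypothesis (1). Thus
$G(\F_{\ell^k})$ is regular over $\F_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{horizontal}]
Let $D$ be the finite group of Lemma~\ref{anchor}(3). The homomorphisms $D\to G(\Qb)$
fall into finitely many conjugacy classes, with representatives defined over a Galois
number field $L_0$. The scheme $\Hom(D,G)$ is of finite type over $\Z$. By
constructibility, the reductions of these representatives meet every conjugacy class in
all but finitely many characteristics. Hypothesis (2) of Proposition~\ref{exact}
therefore holds for almost all $\ell$ which split completely in $L_0$.

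Choose a large prime $r_1$, and then a large prime $r_2\equiv1\pmod{2k}$ which is
unramified in $L_0(\mu_{r_1})$. Apply Proposition~\ref{existence} with $M=1$. If
$z\ne1$ lies in $Z(\Qb)$, there is an irreducible representation of $G$ on which $z$ is
a non-trivial scalar. The trace of $\tau$ on it is positive, so $[z\tau]\ne[\tau]$.
Hence hypothesis (1) holds for almost all $\ell$.

Let $E$ be the number field generated by the values of the fundamental characters on the
Frobenius classes of the system. For almost all $\lambda$, the residue field of $E$ at
$\lambda$ is generated by the reductions of these values. By the Chebotarev theorem,
these reductions are the values of the fundamental characters on
$\rb_\lambda(\Gamma_K)$. If this group is conjugate to $G(\F_q)$, they generate $\F_q$,
since the fundamental characters map $G(\F_q)$ onto $\F_q^{\rank G}$ by Steinberg's
cross-section \cite{St1}.

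Let $\widetilde E$ be the Galois closure of $EL_0(\mu_{r_1r_2})$ over $\Q$. Choose
$\sigma_0\in\Gal(\widetilde E/\Q)$ which is trivial on $L_0(\mu_{r_1})$ and generates
$\Gal(\Q(\mu_{r_2})/\Q)$. For a power $\sigma$ of $\sigma_0$, let $j(\sigma)$ be the least
positive integer such that $\sigma^{j(\sigma)}$ is trivial on $E$. Consider the places
$\lambda$ whose Frobenius element in $\Gal(\widetilde E/\Q)$ is $\sigma$. For these,
$\ell\equiv1\pmod{r_1}$, the prime $\ell$ splits completely in $L_0$, and $E$ has residue
degree $j(\sigma)$. So for almost all of them, Propositions~\ref{untwisted} and
\ref{exact} apply, with $q=\ell^{j(\sigma)}$.

Take first $\sigma=\sigma_0$. Then $\ell$ is a primitive root modulo $r_2$, and
$\ell^{j(\sigma_0)}\equiv\pm1\pmod{r_2}$. Hence $k$ divides $j(\sigma_0)$. Now take
$\sigma=\sigma_0^{j(\sigma_0)/k}$, so that $j(\sigma)=k$. We conclude that
$G(\F_{\ell^k})$ is regular over $\F_p$ for almost all $\ell$ whose Frobenius class in
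$\Gal(\widetilde E/\Q)$ contains $\sigma$. These primes have positive density.
\end{proof}

\end{document}
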